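\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
{\catcode`@=11\global\let\c@equation=\c@theorem}
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\pfr}{{\mathfrak p}}
\newcommand{\gtop}{g_{\rm top}}
\newcommand{\gz}{g_{\zz}}
\newcommand{\sh}{\widehat{\sigma}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\diman}{\dim_{\rm an}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\qquad \rule{2mm}{2mm} \bigskip}

\begin{document}

\title{On the topological slice genus of a torus knot}
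\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Levine--Tristram signatures of a knot determine its topological slice genus up to an error which depends only on the number of generators of its Alexander module. If $r$ generators suffice, then the knot bounds a locally flat surface in the $4$-ball whose genus exceeds the signature bound by at most $2r+4$. The complement of this surface has infinite cyclic fundamental group.

In particular, the topological slice genus of every torus knot $T_{p,q}$ lies within $6$ of the signature bound. Its ratio to the smooth slice genus therefore tends to $1/2$ as $p,q\to\infty$. This settles a problem left open by Baader--Feller--Lewark--Liechti, McCoy and Baader--Banfield--Lewark. The best earlier upper bound for the limit known to us is $14/27$.

The setting has a parallel in a construction of Leichtnam, L\"uck and Kreck. The introduction closes with an account of this and of other earlier work.
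\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $K\subset S^3$ be an oriented knot. Its topological slice genus $\gtop(K)$ is the least genus of a compact connected oriented locally flat surface in $D^4$ with boundary $K$. If the complement of the surface is required to have fundamental group $\zz$, one obtains a number $\gz(K)\ge\gtop(K)$.

Fix a Seifert matrix $S$ of $K$, of size $2g$, and let $\Delta_K$ be the Alexander polynomial. For a complex number $\omega\ne1$ of norm one, let $\sigma_\omega(K)$ be the signature of $(1-\omega)S+(1-\overline\omega)S^T$. Put
$$\sh(K)=\max\{|\sigma_\omega(K)| \;:\; |\omega|=1,\ \omega\neq1,\ \Delta_K(\omega)\ne0\}.$$
This is an even integer. The Murasugi--Tristram inequality holds for locally flat surfaces \cite{Powell} and gives the \emph{signature bound}
\begin{equation}\label{lower}
\sh(K)/2\le\gtop(K).
\end{equation}

The smooth slice genus of the torus knot $T_{p,q}$ is $(p-1)(q-1)/2$ by Kronheimer and Mrowka \cite{KM}. For large $p$ and $q$ the left side of \eqref{lower} is about half of this number. The problem we address is where $\gtop(T_{p,q})$ lies between the two.

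Let $\Lambda=\zz[t,t^{-1}]$ with the involution $\overline t=t^{-1}$, and let $H(K)=\coker(tS-S^T)$ be the Alexander module. Write $\kappa(\pfr)$ for the residue field of a prime ideal $\pfr\subset\Lambda$, and define
\begin{equation}\label{def r}
r(K)=\max_{\pfr}\ \dim_{\kappa(\pfr)}H(K)\otimes_\Lambda\kappa(\pfr).
\end{equation}
This number is at most the number of generators of $H(K)$. If $r(K)=0$, then $H(K)=0$, and $\gz(K)=0$ by Freedman's theorem \cite{FQ}. So we may concentrate on the case $r(K)\ge1$.

Two further numbers occur in the proof. Let $a(S)$ be the largest dimension of a subspace of $\qq^{2g}$ on which the bilinear form $S$ vanishes identically. The difference
$$m(S)=g-a(S)$$
is Taylor's invariant \cite{Taylor}. Let $\rho(S)$ be the dimension of the anisotropic part of the hermitian form $(1-t)S+(1-t^{-1})S^T$ over the field $\qq(t)$. It depends only on the Witt class of this form.

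\begin{theorem}\label{main}
Let $K$ be a knot with Seifert matrix $S$ and with $r(K)\ge1$.
\begin{enumerate}
\item Splitting
$$\gz(K)\le m(S)+r(K)+1;$$
\item Descent
$$2m(S)=\rho(S);$$
\item Signature estimate
$$\rho(S)\le\sh(K)+2r(K)+6.$$
\end{enumerate}
\end{theorem}

The three assertions are proved in Sections \ref{sec split}, \ref{sec descent} and \ref{sec witt}. Together with \eqref{lower} and Freedman's theorem they give our main result.

\begin{corollary}\label{cor general}
For every knot $K$ we have
$$\frac{\sh(K)}2\;\le\;\gtop(K)\;\le\;\gz(K)\;\le\;\frac{\sh(K)}2+2r(K)+4.$$
\end{corollary}

Neither the Seifert genus nor the degree of $\Delta_K$ enters the error term. Since $r(T_{p,q})=1$, we obtain the following in Section \ref{sec torus}.

\begin{corollary}\label{cor torus}
For all coprime integers $p,q\ge2$ we have
$$\frac{\sh(T_{p,q})}2\;\le\;\gtop(T_{p,q})\;\le\;\frac{\sh(T_{p,q})}2+6.$$
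In particular $\gtop(T_{p,q})=pq/4+O(p+q)$, and
$$\lim_{p,q\to\infty}\frac{\gtop(T_{p,q})}{(p-1)(q-1)/2}=\frac12.$$
The same statements hold for $\gz$.
\end{corollary}

The error is also at most $6$ for all two-bridge knots and all knots of tunnel number one (Example \ref{exa bridge}). For arbitrary knots some term linear in $r(K)$ is unavoidable (Remark \ref{rem sharp}). We do not decide whether the signature bound is attained exactly for every torus knot, and we do not claim that the constant $6$ is optimal.

It remains to describe the earlier work and what we take from it.

Rudolph \cite{Rudolph} discovered that the two slice genera of a torus knot can differ. Baader, Feller, Lewark and Liechti \cite{BFLL} bounded the limit in Corollary \ref{cor torus} by $3/4$. McCoy \cite{McCoy} improved this to $2/3$, and Baader, Banfield and Lewark \cite{BBL} to $14/27$. The last paper also shows that the signature bound is attained for three strands and is off by at most one for four and six strands. These results come from explicit subsurfaces and explicit twisting operations.

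Our setting has a parallel in the construction of Leichtnam, L\"uck and Kreck \cite{LLK}. They close up an algebraic Poincar\'e pair by attaching a truncation of its boundary. This can be done when the image of the middle differential of the boundary is a direct summand. Questions about a manifold with boundary then become computations with one class in an $L$-group.

For a knot, the relevant pair comes from a $4$-manifold with fundamental group $\zz$ which bounds the zero surgery. The middle differential of the boundary presents $H(K)$. Over $\qq(t)$ the condition of \cite{LLK} holds, and the resulting class is the Witt class which defines $\rho(S)$. Over $\Lambda$, where it would be needed for constructing surfaces, the condition holds only if $H(K)=0$. However, by \eqref{def r} it fails by at most $r(K)$ dimensions at every prime. Parts (a) and (b) of Theorem \ref{main} show that a failure of this size costs at most $r(K)+1$ in genus. Hence the main computation may still be done with this Witt class. We write the proofs in terms of matrices.

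The passage from matrices to surfaces is a theorem of Feller and Lewark \cite{FL}, which rests on \cite{FQ} and on work of Borodzik and Friedl. Lowering a genus by splitting hyperbolic planes off an equivariant intersection form is the strategy of Lee and Wilczy\'nski \cite{LW} in closed $4$-manifolds. Part (b) is a hermitian analogue of the Amer--Brumer theorem on pencils of quadratic forms (see \cite{EKM}).

Part (c) has two predecessors. Borodzik and Friedl \cite{BF2} determined the least size of a presentation of the Blanchfield pairing over the real numbers. Livingston \cite{Liv} introduced $\rho$ as a lower bound for the slice genus and computed it for four times a given class from the signature function. We have to treat the class itself, and for this we use a theorem of Suresh \cite{Suresh} on Galois cohomology. The new contribution is the resulting upper bound for the genus, with an additive error controlled by $r(K)$ alone.

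\section{Splitting the middle differential}\label{sec split}

A hermitian matrix $A$ of size $n$ over $\Lambda$ with $\det A\ne0$ defines the form $\lambda(v,w)=\overline v^{\,T}Aw$ on $\Lambda^n$. It also defines the linking form
$$\coker(A)\times\coker(A)\to\qq(t)/\Lambda,\qquad (v,w)\mapsto\overline v^{\,T}A^{-1}w.$$
We say that $A$ \emph{presents} this linking form. Its isometry class does not change if $A$ is replaced by a congruent matrix, or if an orthogonal summand which is invertible over $\Lambda$ is removed.

\begin{theorem}[Feller--Lewark {\cite[Theorem 1.1]{FL}}]\label{thm FL}
Suppose that the Blanchfield pairing of $K$ is presented by a hermitian matrix $A(t)$ of size $2k$ over $\Lambda$ such that $A(1)$ has signature zero. Then $\gz(K)\le k$.
\end{theorem}

The various conventions for the Blanchfield pairing differ by mirroring or reversing $K$. Neither operation changes $\gz(K)$ or $r(K)$.

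\begin{lemma}\label{lem matrix}
The Blanchfield pairing of $K$ is presented by a hermitian matrix $A(t)$ of size $2g$ such that $A(1)$ has signature zero and $\lambda$ vanishes on a direct summand of $\Lambda^{2g}$ of rank $a(S)$.
\end{lemma}
\proof
Put $a=a(S)$. Intersect an $a$-dimensional subspace on which $S$ vanishes with $\zz^{2g}$. This gives a direct summand on which the unimodular skew form $S-S^T$ vanishes. A basis of it can be taken as the first $a$ vectors of a symplectic basis of $\zz^{2g}$. In this basis
$$S=\begin{pmatrix}B&C+I\\ C^T&D\end{pmatrix},$$
where $B$ and $D$ are symmetric of size $g$, and the upper left $a\times a$ block of $B$ is zero. The Blanchfield pairing is presented by
$$A(t)=\begin{pmatrix}B&I+(1-t^{-1})C\\ I+(1-t)C^T&(1-t)(1-t^{-1})D\end{pmatrix}.$$
Indeed, this is Ko's matrix \cite{Ko}, \cite[Section 2]{BF1}, with half of the basis multiplied by a unit. The matrix $A(1)=\left(\begin{smallmatrix}B&I\\ I&0\end{smallmatrix}\right)$ has signature zero, and $\lambda$ vanishes on the span of the first $a$ basis vectors.
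\qed

We need two results from commutative algebra. The first is that finitely generated projective $\Lambda$-modules are free \cite{Swan}. The second is the following case of the theorem of Eisenbud and Evans \cite[Theorem A]{EE}. Let $M\subset\Lambda^n$ be a submodule. Suppose that for every prime $\pfr$ the image of $M$ in $\kappa(\pfr)^n$ spans a subspace of dimension greater than the Krull dimension of $\Lambda/\pfr$. Then $M$ contains a unimodular vector, that is, a vector whose entries generate the unit ideal.

\begin{lemma}\label{lem split}
Let $A$ be a hermitian matrix of size $n$ over $\Lambda$ with $\det A\ne0$. Let $r\ge1$ be an integer with $\dim\coker(A)\otimes\kappa(\pfr)\le r$ for all primes $\pfr$. Suppose that $\lambda$ vanishes on a direct summand $L\subset\Lambda^n$ of rank $a\ge r+2$. Then $A$ is congruent to
$$A'\oplus\begin{pmatrix}0&1\\1&c\end{pmatrix}$$
for some $c\in\Lambda$, where the form of $A'$ vanishes on a direct summand of rank $a-1$.
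\end{lemma}
\proof
We apply the theorem of Eisenbud and Evans to $M=AL$. Over $\kappa(\pfr)$ the square matrix $A$ has a kernel of dimension at most $r$. Since $L$ is a direct summand, the image of $M$ spans a subspace of dimension at least $a-r\ge2$. This suffices for $\pfr\ne0$, because then $\dim\Lambda/\pfr\le1$. For $\pfr=0$ the subspace has dimension $a\ge3$, and $\dim\Lambda=2$.

Hence there is $v\in L$ such that $Av$ is unimodular. Choose $w\in\Lambda^n$ with $\lambda(w,v)=1$. The Gram matrix of $v,w$ is $\left(\begin{smallmatrix}0&1\\1&c\end{smallmatrix}\right)$ with $c=\lambda(w,w)$, and it is invertible. So $\Lambda^n$ is the orthogonal sum of $\Lambda v\oplus\Lambda w$ and a module $N'$. This module is projective and therefore free.

Put $L'=\{u\in L\mid\lambda(w,u)=0\}$. Then $L=\Lambda v\oplus L'$. The module $L'$ is orthogonal to both $v$ and $w$, so it lies in $N'$. It is a direct summand of $\Lambda^n$, and hence of $N'$.
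\qed

Now we prove Theorem \ref{main} (a). Put $a=a(S)$ and $r=r(K)$. If $a\le r+1$, then $\gz(K)\le g\le m(S)+r+1$ by Lemma \ref{lem matrix} and Theorem \ref{thm FL}.

Otherwise we apply Lemma \ref{lem split} $a-r-1$ times, starting with the matrix of Lemma \ref{lem matrix}. Each step removes an invertible summand which has signature zero at $t=1$. So it changes neither the cokernel, nor the linking form, nor the signature at $t=1$. We arrive at a matrix of size
$$2g-2(a-r-1)=2\,(m(S)+r+1),$$
and Theorem \ref{thm FL} gives the claim.

\section{Descent of isotropic subspaces}\label{sec descent}

Put $G=S+S^T$, $\Omega=S-S^T$ and $y=(t+1)/(t-1)$. Then $E=\qq(t)$ equals $\qq(y)$, the involution is given by $\overline y=-y$, and
\begin{equation}\label{cayley}
(1-t)S+(1-t^{-1})S^T=\frac{(1-t)(1-t^{-1})}2\,(G+y\Omega).
\end{equation}
The scalar factor is fixed by the involution and does not affect isotropy. So $\rho(S)$ is the dimension of the anisotropic part of
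$$h(v,w)=\overline v^{\,T}(G+y\Omega)w,\qquad v,w\in E^{2g}.$$
This hermitian form is non-degenerate because $\Omega$ is invertible.

Let $\calo\subset E$ be the discrete valuation ring of functions which are regular at $y=\infty$. We use the splitting of vector bundles on the projective line in the following form (see \cite{HM}). Let $N$ be a $\qq[y]$-lattice and $P$ an $\calo$-lattice, both of full rank in $E^n$. Then there are a basis $b_1,\dots,b_n$ of $N$ and integers $d_1,\dots,d_n$ such that the vectors $y^{d_i}b_i$ form a basis of $P$. For every integer $k$ it follows that
\begin{equation}\label{count}
\dim_\qq(N\cap y^kP)=\sum_{i=1}^n\max(d_i+k+1,0).
\end{equation}

\begin{lemma}\label{lem descent}
Suppose that $h$ vanishes on an $E$-subspace $U\subset E^{2g}$ of dimension $a$. Then $S$ vanishes on a subspace of $\qq^{2g}$ of dimension at least $a$.
\end{lemma}
\proof
\emph{The lattices over $\qq[y]$.} Put $T=-\Omega^{-1}G$. Then $G+y\Omega=\Omega(y-T)$ and $T^T\Omega=G$. The dual of the lattice $N=\qq[y]^{2g}$ with respect to $h$ is
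$$N^\#=\{w\mid h(N,w)\subset\qq[y]\}=(y-T)^{-1}N.$$
By division with remainder, every $w\in N^\#$ can be written uniquely as $n+(y-T)^{-1}v$ with $n\in N$ and $v\in\qq^{2g}$. Put $\theta(w)=v$. Then $\theta\colon N^\#\to\qq^{2g}$ is a $\qq$-linear surjection with kernel $N$.

Let $w,w'\in N^\#$ have images $v,v'$ under $\theta$. Modulo $\qq[y]$, the value $h(w,w')$ equals
$$-\bigl((y+T)^{-1}v\bigr)^T\Omega v'\;\in\;-y^{-1}\,v^T\Omega v'+y^{-2}\,v^TGv'+y^{-3}\calo.$$
Since $2S=G+\Omega$, we conclude
\begin{equation}\label{residue}
h(w,w')\in y^{-3}\calo\quad\Longrightarrow\quad v^TSv'=0.
\end{equation}

\emph{The lattice over $\calo$.} The form $y^{-1}h$ has matrix $\Omega+y^{-1}G$, so it is unimodular on $P_0=\calo^{2g}$. Let $e_1,\dots,e_a$ be a basis of the direct summand $U\cap P_0$. Choose $f_1,\dots,f_a\in P_0$ with $y^{-1}h(e_i,f_j)=\delta_{ij}$. The span of the $e_i$ and $f_j$ is unimodular. Let $W$ be its orthogonal complement in $P_0$. For an integer $l\ge0$ put
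$$P=y^{-2}\Bigl(\bigoplus_i\calo\,y^le_i\ \oplus\ \bigoplus_j\calo\,y^{-l}f_j\ \oplus\ W\Bigr).$$
The form $y^3h$ is $\calo$-valued and unimodular on $P$. By \eqref{residue}, $S$ vanishes on the subspace
$$L=\theta(N^\#\cap P).$$
We show that $\dim L\ge a$ if $l$ is large.

\emph{The dimension of $L$.} Choose a basis $b_1,\dots,b_{2g}$ of $N^\#$ such that the $y^{d_i}b_i$ form a basis of $P$. Let $b_i^*$ be the dual basis with respect to $h$. It is a basis of $N$. Since $P$ is its own dual with respect to $y^3h$, the vectors $y^{-3-d_i}b_i^*$ form a basis of $P$.

For large $k$ the map $\theta$ is surjective on $N^\#\cap y^kP$. So \eqref{count}, applied to $N^\#$ and to $N$, gives
$$2g=\sum_i(d_i+k+1)-\sum_i(-3-d_i+k+1)=2\sum_id_i+6g.$$
Thus $\sum_i(d_i+1)=0$. Using \eqref{count} with $k=0$ we get
\begin{align*}
\dim L&=\sum_i\bigl(\max(d_i+1,0)-\max(-d_i-2,0)\bigr)\\
&=\sum_i(d_i+1)+\#\{i\mid d_i\le-2\}\;=\;\#\{i\mid d_i\le-2\}.
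\end{align*}

Fix an $E$-basis $u_1,\dots,u_a$ of $U$ which is contained in $N$, and let $w\in N^\#\cap yP$. Then $h(u_j,w)$ is a polynomial. The vector $u_j$ is orthogonal to all $e_i$ and to $W$, so this polynomial lies in $y^{-1-l}h(u_j,P_0)$. For large $l$, independently of $w$, it therefore vanishes at infinity and is zero. Hence $N^\#\cap yP$ is contained in $U^\perp$, which has dimension $2g-a$.

Every $b_i$ with $d_i\ge-1$ belongs to $N^\#\cap yP$. So there are at most $2g-a$ such indices, and $\dim L\ge a$.
\qed

Conversely, if $S$ vanishes on $L\subset\qq^{2g}$, then $h$ vanishes on $L\otimes_\qq E$. So the Witt index of $h$ is $a(S)$, and $\rho(S)=2g-2a(S)$. This proves Theorem \ref{main} (b).

\section{Computations in Witt groups}\label{sec witt}

Put $x=y^2$. The fixed field of the involution on $E$ is $F=\qq(x)$. Every non-degenerate hermitian form $k$ over $E$ can be diagonalized as $\langle a_1,\dots,a_n\rangle$ with $a_i\in F^\times$. We write $\diman k$ for the dimension of its anisotropic part.

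For real $\xi<0$ let $s_k(\xi)$ be the signature of the complex hermitian matrix obtained by substituting $y=i\sqrt{-\xi}$ in a matrix of $k$. We disregard finitely many values of $\xi$. Then the step function $s_k$ depends only on $k$, and $s_k(\xi)=\sum_i\sign a_i(\xi)$. By \eqref{cayley}, $s_h$ is the Levine--Tristram signature function in another coordinate. In particular $\max|s_h|=\sh(K)$.

In this section we abbreviate $\sh=\sh(K)$ and $r=r(K)\ge1$. We first find a small form with the same signatures as $h$. Then we show that the difference is small as well.

\begin{lemma}\label{lem signatures}
There is a non-degenerate diagonal form $d$ of dimension $\sh+2r$ with $s_d=s_h$.
\end{lemma}
\proof
The determinant of $G+y\Omega$ is a polynomial $\Phi\in\qq[x]$. For $\xi<0$ define the integer
$$j(\xi)=\tfrac12\bigl(s_h(\xi+0)-s_h(\xi-0)\bigr).$$
It is zero unless $\Phi(\xi)=0$. Its absolute value is at most the nullity of $G+y\Omega$ at $y=i\sqrt{-\xi}$. By \eqref{cayley} this nullity is the corank of $tS-S^T$ at a point of the unit circle. Hence $|j(\xi)|\le r$.

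The number of negative eigenvalues changes by $-j(\xi)$ at $\xi$. So $j(\xi)$ is odd if and only if $\Phi$ changes sign at $\xi$. Consequently, for an irreducible factor $p\in\qq[x]$ of $\Phi$, the parity of $j$ is the same at all negative roots of $p$.

Let $n_p\le r$ be the maximum of $|j|$ over these roots, and put $n_p=0$ if there are none. At each such root we can then write
$$j(\xi)=\varepsilon_1(\xi)+\dots+\varepsilon_{n_p}(\xi),\qquad\varepsilon_i(\xi)\in\{\pm1\}.$$
For $i=1,\dots,r$ let $\Phi_i$ be the product of the distinct monic irreducible factors $p$ with $n_p\ge i$.

Call a polynomial \emph{split} if it is $\pm1$ times a product of factors $x-c$ with $c\in\qq$. Every function with values $\pm1$ and finitely many jumps, all at rational points, is the sign of a split polynomial. So we can choose split polynomials $c_i$, without common roots with $\Phi$, such that $\sign(c_i\Phi_i)$ jumps by $2\varepsilon_i(\xi)$ at every negative root $\xi$ of $\Phi_i$. The function
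$$s'=s_h-\sum_{i=1}^r\sign(c_i\Phi_i)$$
then jumps only at roots of the $c_i$, and these are rational.

Put $n=\sh+r$. We have $|s'|\le n$ and $s'\equiv n\bmod2$. For $l=1,\dots,n$ choose a split polynomial $c_l'$ which is positive where $l\le(n+s')/2$ and negative elsewhere on $(-\infty,0)$. Then $s'=\sum_l\sign c_l'$, and
$$d=\langle c_1\Phi_1,\dots,c_r\Phi_r,c_1',\dots,c_n'\rangle$$
has the required properties.
\qed

Let $I^nF$ be the $n$-th power of the fundamental ideal in the Witt ring of quadratic forms over $F$, and put $F'=F(\sqrt{-1})$. We use the following results.

\begin{itemize}
\item[(i)] A quadratic form over $F$ is torsion in the Witt ring if its signature vanishes at every ordering of $F$ (Pfister, see \cite{EKM}).

\item[(ii)] There are isomorphisms $I^nF'/I^{n+1}F'\cong H^n(F';\zz/2)$ which take $n$-fold Pfister forms to symbols \cite{OVV}. The field $F'=\qq(\sqrt{-1})(x)$ has cohomological $2$-dimension $3$. Hence $I^4F'=0$, and this implies that $I^4F$ is torsion free \cite[\S35]{EKM}.

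\item[(iii)] Let $s\colon F'\to F$ be a non-zero $F$-linear map with $s(1)=0$, and let $s_*$ be the associated transfer. Then the sequence
$$I^3F'\xrightarrow{\ s_*\ }I^3F\xrightarrow{\ \langle1,1\rangle\otimes-\ }I^4F$$
is exact \cite[\S40]{EKM}.

\item[(iv)] For the function field of a curve over a totally imaginary number field, every element of $H^3(-;\zz/2)$ is a single symbol (Suresh \cite{Suresh}). This applies to $F'$.
\end{itemize}

\begin{lemma}\label{lem torsion}
Let $k=\langle a_1,\dots,a_{2l}\rangle$ be a hermitian form over $E$ with $a_i\in F^\times$. Suppose that $s_k=0$ and that $(-1)^la_1\cdots a_{2l}$ is a square in $F$. Then $\diman k\le6$.
\end{lemma}
\proof
View $v\mapsto k(v,v)$ as a quadratic form $q$ over $F$. It is given by
$$q=\langle1,-x\rangle\otimes\langle a_1,\dots,a_{2l}\rangle.$$
This construction takes anisotropic forms to anisotropic forms and hyperbolic forms to hyperbolic forms, and it doubles dimensions. Hence $\diman q=2\diman k$. The second factor of $q$ has even dimension and trivial signed discriminant. So it lies in $I^2F$, and $q\in I^3F$.

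Consider an ordering of $F$. If $x>0$, the first factor of $q$ has signature zero. Suppose $x<0$. In the real closure, $x$ lies in one of the open intervals into which the real zeros and poles of the $a_i$ divide the negative axis. The signs of the $a_i$ are constant on this interval. So the second factor has signature zero because $s_k=0$. By (i), $q$ is torsion.

Now $\langle1,1\rangle\otimes q$ is a torsion element of $I^4F$, and it vanishes by (ii). By (iii) we have $q=s_*(q')$ in the Witt ring for some $q'\in I^3F'$. By (ii) and (iv) we may take $q'$ to be a $3$-fold Pfister form. It has dimension $8$ and contains $\langle1\rangle$ as an orthogonal summand. The plane $s_*\langle1\rangle$ is hyperbolic because $s(1)=0$. Therefore $\diman q\le14$ and $\diman k\le7$. Since $k$ has even dimension, the claim follows.
\qed

Now we prove Theorem \ref{main} (c). Take $d$ from Lemma \ref{lem signatures} and diagonalize $h$. The diagonal form $h\oplus(-d)$ has even dimension $2l$, and its signature function is zero. So exactly $l$ of its entries are negative at almost every $\xi<0$. Hence the product $\delta\in F^\times$ of its entries with $(-1)^l$ is positive at almost every $\xi<0$.

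The form $d$ has positive dimension since $r\ge1$. Let $d'$ be obtained from $d$ by multiplying one entry by $\delta$. Then $s_{d'}=s_d$, and $k=h\oplus(-d')$ satisfies the hypotheses of Lemma \ref{lem torsion}. As $h$ is Witt equivalent to $d'\oplus k$, we obtain
$$\rho(S)=\diman h\le\dim d'+\diman k\le\sh+2r+6.$$
This completes the proofs of Theorem \ref{main} and Corollary \ref{cor general}.

\section{Torus knots}\label{sec torus}

\begin{lemma}\label{lem rank}
If the group of $K$ is generated by $n$ elements, then $r(K)\le n-1$.
\end{lemma}
\proof
Let $\overline X$ be the infinite cyclic covering of the knot exterior, and let $\overline{*}$ be the preimage of a base point. The $\Lambda$-module $H_1(\overline X,\overline{*})$ is generated by lifts of $n$ loops which generate the group. It is an extension of the free module $(t-1)\Lambda$ by $H(K)$, and so it is isomorphic to $H(K)\oplus\Lambda$. Now tensor with $\kappa(\pfr)$.
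\qed

The group of $T_{p,q}$ is $\langle u,v\mid u^p=v^q\rangle$. So $r(T_{p,q})\le1$, and the inequalities in Corollary \ref{cor torus} follow from Corollary \ref{cor general}.

To get the asymptotic statement we use the classical formula for the signatures of torus knots \cite{Lith}. Let $\omega=e^{2\pi i\vartheta}$ with $0<\vartheta<1$, and suppose that $\omega$ is not a root of the Alexander polynomial. Consider the points $(j/p,k/q)$ with $0<j<p$ and $0<k<q$. Up to sign, $\sigma_\omega(T_{p,q})$ is the number of these points which lie in the region
$$R_\vartheta=\{(\alpha,\beta)\in[0,1]^2\mid\vartheta<\alpha+\beta<\vartheta+1\},$$
minus the number of those which do not.

The region $R_\vartheta$ is a convex polygon of area $1-\vartheta^2/2-(1-\vartheta)^2/2$. The number of our points in it is $pq$ times this area, up to an error $O(p+q)$ which is uniform in $\vartheta$. Hence
$$|\sigma_\omega(T_{p,q})|=2\vartheta(1-\vartheta)\,pq+O(p+q).$$
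Taking the maximum over $\vartheta$ gives $\sh(T_{p,q})=pq/2+O(p+q)$. This finishes the proof of Corollary \ref{cor torus}.

\begin{example}\label{exa bridge}\em
The group of a knot with tunnel number $n$ has $n+1$ generators. By Lemma \ref{lem rank} and Corollary \ref{cor general}, such a knot satisfies
$$0\le\gtop(K)-\sh(K)/2\le2n+4.$$
For a knot with bridge number or braid index $b$ the same argument bounds the difference by $2b+2$. For instance, a two-bridge knot whose signature function vanishes bounds a locally flat surface of genus at most $6$, however large its Seifert genus is.
\end{example}

\begin{remark}\label{rem sharp}\em
The error term in Corollary \ref{cor general} cannot be replaced by one which grows more slowly than linearly in $r(K)$. There are algebraically slice knots of genus one for which Casson--Gordon invariants force the slice genus of the $n$-fold connected sum to grow linearly in $n$ \cite{Gilmer}. These obstructions also apply to locally flat surfaces. The sums have $\sh=0$ and $r\le2n$.
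\end{remark}

\end{document}
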